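# Reflexive Banach spaces are bi-Lipschitz equivalent to stable metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every reflexive Banach space carries a stable metric that is bi-Lipschitz equivalent to its norm. For separable spaces the distortion is at most 3, and this is optimal. This answers Kalton's embedding problems of 2007 affirmatively. In the other direction, a Banach space that embeds coarsely or uniformly into a stable metric space is weakly sequentially complete. Hence stability characterizes reflexivity among spaces not containing $\ell_1$, and Kalton's property $Q$ does not imply embeddability into a reflexive space. We also construct a nontrivial monothetic Polish group on which every weakly almost periodic function is constant.

## 1. Introduction

Banach spaces are real. A metric $d$ is *stable* [KM] if

$$\lim_n\lim_m d(x_n,y_m)=\lim_m\lim_n d(x_n,y_m)$$

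for all bounded sequences for which both sides exist. Equivalently, the identity holds for all bounded sequences when $n$ and $m$ run along any two ultrafilters.

We use the same word for any real function of two variables that is bounded on bounded sets and satisfies this identity. On a subset of a Banach space, "bounded" refers to the norm. On an abstract set, every subset counts as bounded. The maximum of two stable functions is stable.

Suppose a map $\varphi$ between metric spaces satisfies

$$\kappa(d(x,y))\le d(\varphi x,\varphi y)\le\omega(d(x,y))$$

with $\kappa,\omega$ nondecreasing. It is a *uniform embedding* if $\kappa(t)>0$ for $t>0$ and $\omega(0+)=0$. It is a *coarse embedding* if $\omega$ is finite and $\kappa(t)\to\infty$ as $t\to\infty$.

### Previous results

Ben Yaacov, Berenstein and Ferri [BBF] proved that a metrizable group embeds into the isometry group of a reflexive space if and only if it has a compatible left-invariant stable metric.

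For general metric spaces only one direction was known. Kalton [K] proved that every stable metric space embeds into a reflexive space by a map that is both a coarse and a uniform embedding. He asked about the converse [K, Problems 6.1 and 6.2]:

> Does every (separable) reflexive space embed coarsely, uniformly, or in both senses at once, into a stable metric space? Does at least the unit ball of every separable reflexive space embed uniformly into one?

Kalton suspected a negative answer to the first problem (see [BSZ]). Both are listed as open in [BL, Problems 31 and 32]. The closest previous result is due to Baudier, Schlumprecht and Zsák [BSZ], who showed that reflexive spaces satisfy a necessary condition called upper stability.

The known obstruction to embedding into reflexive or stable spaces is the failure of Kalton's *property $Q$*. This is a concentration inequality for Lipschitz maps on interlacing graphs, and it is equivalent to upper stability [BSZ]. Kalton [K] used it to exclude $c_0$, the James space, and all nonreflexive spaces with the alternating Banach–Saks property. He also constructed a nonreflexive quasi-reflexive space that has property $Q$. Whether $Q$ implies embeddability into a reflexive space is asked in [GLZ, §4] and [BL, Problem 33].

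### New results

**Theorem A.**

1. Every reflexive Banach space has a stable metric $d$ with $\frac1{30}\|x-y\|\le d(x,y)\le\|x-y\|$.
2. Let $X$ be a separable Banach space, and let $M\subseteq X$ be a set whose bounded subsets are relatively weakly compact. For example, take $M=X$ reflexive. Then $M$ has a stable metric $d$ with $\frac13\|x-y\|\le d(x,y)\le\|x-y\|$.
3. The constant $\frac13$ is optimal, even for renormings of $\ell_2$.

This answers every version of Kalton's two problems. Combined with his theorem, it gives the analogue of [BBF] for arbitrary metric spaces.

**Corollary.** A metric space embeds coarsely (respectively uniformly, or in both senses at once) into a reflexive Banach space if and only if it so embeds into a stable metric space.

For a reflexive space with a monotone basis, the metric is the Hausdorff distance between the sets of partial sums of $x$ and of $y$. It cannot in general be translation invariant, since Tsirelson's space has no compatible invariant stable metric [R, BBF].

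**Theorem B.** Let $X$ be a Banach space. If $X$ embeds coarsely, or its unit ball $B_X$ embeds uniformly, into a stable metric space or a reflexive Banach space, then $X$ is weakly sequentially complete.

When the norm of $X$ is itself stable, the conclusion is due to Guerre and Lapresté [GL]. By Rosenthal's $\ell_1$ theorem, a weakly sequentially complete space not containing $\ell_1$ is reflexive. Theorems A and B therefore give a metric characterization of reflexivity.

**Corollary.** For a Banach space $X$ not containing $\ell_1$, the following are equivalent:

- $X$ is reflexive;
- $X$ is bi-Lipschitz equivalent to a stable metric space;
- $X$ embeds coarsely into a stable metric space or a reflexive space;
- $B_X$ embeds uniformly into a stable metric space or a reflexive space.

The hypothesis is needed because $\ell_1$ is stable. Quasi-reflexive spaces do not contain $\ell_1$. So Kalton's example has property $Q$, yet it does not embed coarsely into a reflexive space, and its ball does not embed uniformly into one. This answers the question in [GLZ] and [BL, Problem 33] negatively.

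Our last result returns to groups. Megrelishvili [M] showed that the group of increasing homeomorphisms of $[0,1]$ has only constant weakly almost periodic (WAP) functions. Among abelian groups, it was known that WAP functions need not generate the topology [FG, BBF]. To our knowledge, no nontrivial abelian group with only constant WAP functions was known.

**Theorem C.** There is a nontrivial monothetic Polish group on which every continuous weakly almost periodic function is constant. Consequently, all its strongly continuous isometric representations on reflexive spaces are trivial.

## 2. Stable Hausdorff distances

**Lemma 1.** Let $Y,Z$ be Banach spaces, and let $M\subseteq Y$ be a set whose bounded subsets are relatively weakly compact. Let $\mathcal T$ be a nonempty bounded set of finite-rank operators $Y\to Z$ such that:

- **(C1)** $K(y):=\overline{\{Ty:T\in\mathcal T\}}$ is norm compact for every $y\in Y$.
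- **(C2)** If $y_m\in M$, $y_m\to y$ weakly in $Y$, and $T_m\in\mathcal T$, then $T_m(y_m-y)\to0$ weakly.

Then the Hausdorff distance $D(x,y)$ between $K(x)$ and $K(y)$ is a stable pseudometric on $M$, and $D(x,y)\le\sup_{T\in\mathcal T}\|T\|\,\|x-y\|$.

*Proof.* The upper bound is clear. Put

$$e(x,y)=\max_{z\in K(x)}\operatorname{dist}(z,K(y)).$$

This function satisfies the triangle inequality, and $D(x,y)=\max\{e(x,y),e(y,x)\}$. It suffices to show that $e$ is stable.

Take bounded sequences $(x_n),(y_m)$ in $M$ for which both iterated limits exist. Passing to a subsequence, assume $y_m\to y$ weakly. Then $Ty_m\to Ty$ in norm for each $T\in\mathcal T$. Since $K(y)$ is compact,

$$e(y,y_m)\to0.\tag{1}$$

Next, every continuous convex function $\psi:Z\to\mathbb R$ satisfies

$$\liminf_m\ \min_{K(y_m)}\psi\ \ge\ \min_{K(y)}\psi.\tag{2}$$

Indeed, choose $T_m\in\mathcal T$ with $\psi(T_my_m)\le\min_{K(y_m)}\psi+1/m$. By (C1), every subsequence has a further subsequence along which $T_my$ converges to some $z\in K(y)$. Along it, $T_my_m\to z$ weakly by (C2). Weak lower semicontinuity of $\psi$ gives (2).

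Choose $z_n\in K(x_n)$ with $\operatorname{dist}(z_n,K(y))=e(x_n,y)$. Then

$$\operatorname{dist}(z_n,K(y_m))\le e(x_n,y_m)\le e(x_n,y)+e(y,y_m).\tag{3}$$

Apply (1), and (2) with $\psi=\|z_n-\cdot\|$. We get $\lim_m e(x_n,y_m)=e(x_n,y)$. So the first iterated limit is $\ell:=\lim_n e(x_n,y)$. By (1) and (3), the second is at most $\ell$.

For the reverse inequality, fix a free ultrafilter $\mathcal U$ and let $\psi(z)=\lim_{n,\mathcal U}\|z_n-z\|$. This function is convex and 1-Lipschitz. The convergence is uniform on compact sets, so $\min_K\psi=\lim_{n,\mathcal U}\operatorname{dist}(z_n,K)$ for every nonempty compact $K$. By (3) and (2),

$$\lim_m\lim_n e(x_n,y_m)\ge\liminf_m\min_{K(y_m)}\psi\ge\min_{K(y)}\psi=\ell.\qquad\square$$

## 3. The separable case of Theorem A

Let $\Delta=\{0,1\}^{\mathbb N}$. The next lemma provides a substitute for a monotone basis. It is in the spirit of Zippin's embedding theorem [Z] and the selection method of Ghoussoub, Maurey and Schachermayer [GMS].

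**Lemma 2.** Let $X$ be separable and let $W\subseteq X$ be nonempty and weakly compact. Put $|f|=\sup_{w\in W}|f(w)|$ for $f\in X^*$. There are a continuous surjection $\pi:\Delta\to(B_{X^*},w^*)$ and continuous maps $r_k:\Delta\to\Delta$ with finite range such that, for all $s\in\Delta$:

- **(a)** $r_ks$ and $s$ have the same first $k$ digits, and $r_jr_k=r_{\min(j,k)}$;
- **(b)** $|\pi r_ks-\pi s|\to0$ as $k\to\infty$;
- **(c)** $|\pi r_ks|\le3|\pi s|$.

*Proof.* The dual ball is weak* compact and metrizable, so a continuous surjection $\pi$ exists. The weak topology on $W$ is compact and metrizable, so $C(W)$ is separable. Hence $B_{X^*}$ contains a $|\cdot|$-dense sequence $(f_j)_{j\ge1}$. The function

$$h(f)=|f|+\sum_{j\ge1}2^{-j-1}|f-f_j|$$

is bounded and weak* lower semicontinuous on $B_{X^*}$.

Consider the cylinder of points having the same first $k$ digits as $s$. The minimizers of $h\circ\pi$ on this cylinder form a nonempty compact set. Let $r_ks$ be its lexicographically least element. A point selected in one cylinder is also selected in every smaller cylinder containing it. This gives (a).

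Write $g_k=\pi r_ks$ and $g=\pi s$. Then $g_k\to g$ weak* and $h(g_k)\le h(g)$. Removing the $j$th term of the series from $h$ leaves a lower semicontinuous function. Therefore $\limsup_k|g_k-f_j|\le|g-f_j|$, and so $\limsup_k|g_k-g|\le2|g-f_j|$ for every $j$. This proves (b).

Finally, $h(g_k)\le h(g)$ implies $|g_k|-|g|\le\frac12|g_k-g|\le\frac12(|g_k|+|g|)$, which gives (c). $\square$

**Proof of Theorem A(2).** Let $W_n$ be the weak closure of $M\cap nB_X$. Apply Lemma 2 to the weakly compact set $W=\{0\}\cup\bigcup_n n^{-2}W_n$.

Identify $x\in X$ with the function $s\mapsto(\pi s)(x)$. This embeds $X$ isometrically in $C(\Delta)$. The operators $P_kz=z\circ r_k$ on $C(\Delta)$ have finite rank and norm one. By (a), they satisfy $P_jP_k=P_{\min(j,k)}$ and $P_kz\to z$.

Let $\mathcal T=\{P_k|_X:k\ge1\}$. Then (C1) holds, and $x\in K(x)$ for every $x$.

To check (C2), let $y_m\in M$ converge weakly to $y$. All $y_m-y$ lie in a fixed multiple of $W-W$. For each $s$, the set $\{\pi r_ks:k\ge1\}$ is $|\cdot|$-totally bounded by (b). Hence

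$$\sup_k|P_k(y_m-y)(s)|\to0.$$

A bounded pointwise null sequence in $C(\Delta)$ is weakly null, so (C2) holds.

Lemma 1 gives a stable pseudometric $d$ with $d(x,y)\le\|x-y\|$. Suppose $d(x,y)<t$. There are $j,k$ with $\|x-P_ky\|<t$ and $\|y-P_jx\|<t$. By symmetry assume $k\le j$. Then

$$x-y=(x-P_ky)+P_j(P_ky-x)+(P_jx-y),$$

so $\|x-y\|<3t$. $\square$

**Proof of Theorem A(3).** Take a Hilbert space with orthonormal basis $z,u_1,v_1,u_2,v_2,\dots$, and give it the equivalent norm

$$\|x\|=\max\Big\{\tfrac12\|x\|_2,\ \sup_{n>m}|\langle x,-z+2u_n-2v_m\rangle|\Big\}.$$

At $x=z+u_i-v_j$ the inner product equals $-1+2\delta_{in}+2\delta_{jm}$. Thus $\|(z+u_i)-v_j\|$ is $1$ for $i<j$ and $3$ for $i>j$. If $d$ is stable and $c\|x-y\|\le d(x,y)\le\|x-y\|$, the two iterated limits of $d(z+u_i,v_j)$ along free ultrafilters give $3c\le1$. $\square$

## 4. The general case of Theorem A

Throughout this section $X$ is reflexive. Let $\tau$ denote the topology of uniform convergence of operators on norm compact sets. A bounded net of operators that converges pointwise also converges in $\tau$.

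We use three published results.

- **(F1)** (Lindenstrauss; see [AL].) If $X$ has uncountable density $\lambda$, there are projections $(P_\xi)_{\xi\le\lambda}$ of norm at most one with $P_0=0$, $P_\lambda=\mathrm{Id}$ and $P_\xi P_\eta=P_{\min(\xi,\eta)}$. Each map $\xi\mapsto P_\xi x$ is norm continuous, and $P_\xi X$ has density less than $\lambda$ for $\xi<\lambda$.
- **(F2)** (Terenzi [T].) Every separable Banach space has a strong Markushevich basis. This is a biorthogonal system $(e_\gamma,e_\gamma^*)$ such that every $x$ lies in $\overline{\operatorname{span}}\{e_\gamma:e_\gamma^*(x)\ne0\}$.
- **(F3)** (Feder–Saphar [FS].) Let $Z$ be a Banach space, and let $\phi$ be a continuous functional on the space $\mathcal K(X,Z)$ of compact operators. Then $\phi(T)=\sum_j z_j^*(Tx_j)$ for some $x_j\in X$ and $z_j^*\in Z^*$ with $\sum_j\|x_j\|\|z_j^*\|\le\frac32\|\phi\|$.

The formula in (F3) extends $\phi$ to a $\tau$-continuous functional on all bounded operators, of norm at most $\frac32\|\phi\|$.

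**Lemma 3.** There are bounded projections $(Q_\alpha)_{\alpha\in\Omega}$ on $X$ with separable ranges $X_\alpha$, such that $Q_\alpha Q_\beta=0$ for $\alpha\ne\beta$ and $\mathrm{Id}$ lies in the $\tau$-closure of the finite sums $\sum_{\alpha\in F}Q_\alpha$.

*Proof.* Use induction on the density, the separable case being trivial. Take $(P_\xi)$ from (F1). Apply the inductive hypothesis to the range of each $P_{\xi+1}-P_\xi$, and compose the resulting projections with $P_{\xi+1}-P_\xi$.

By induction on $\xi$, the projection $P_\xi$ lies in the $\tau$-closure of the finite sums of distinct projections from stages before $\xi$. Successor steps use continuity of addition. Limit steps use bounded pointwise convergence. $\square$

Fix these projections. Choose a strong Markushevich basis in each $X_\alpha$ and compose its functionals with $Q_\alpha$. Every $x$ lies in the closed span of the vectors $Q_\alpha x$, so the union of these systems is a strong Markushevich basis $(e_\gamma,e_\gamma^*)_{\gamma\in\Gamma}$ of $X$. For $A\subseteq\Gamma$, put $E_A=\overline{\operatorname{span}}\{e_\gamma:\gamma\in A\}$.

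Our metric will be built from two stable pseudometrics.

**Lemma 4.** The pseudometric

$$D_1(x,y)=\sup_{A\subseteq\Gamma}|\operatorname{dist}(x,E_A)-\operatorname{dist}(y,E_A)|$$

is stable.

*Proof.* Let $F_B=\overline{\operatorname{span}}\{e_\gamma^*:\gamma\in B\}$. Since the basis is strong, the preannihilator of $F_B$ is $E_{\Gamma\setminus B}$. By reflexivity, $F_B=E_{\Gamma\setminus B}^\perp$. Thus

$$|x|_B:=\operatorname{dist}(x,E_{\Gamma\setminus B})=\max\{f(x):f\in F_B,\ \|f\|\le1\}.$$

It suffices to show that $p(x,y)=\sup_B(|x|_B-|y|_B)$ is stable.

Let $B_i\to B$ be a convergent net in the compact space $\{0,1\}^\Gamma$. Every finite linear combination of the $e_\gamma^*$ with $\gamma\in B$ eventually belongs to $F_{B_i}$. Hence

$$\liminf_i|y_i|_{B_i}\ge|y|_B\quad\text{whenever }y_i\to y\text{ weakly}.\tag{4}$$

Also, any weak cluster point of functionals $f_i\in F_{B_i}$ vanishes on $E_{\Gamma\setminus B}$, so it lies in $F_B$. Together with (4) and weak compactness of $B_{X^*}$, this shows that

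$$B\mapsto|y|_B\ \text{ is continuous for each }y.\tag{5}$$

Take bounded sequences $(x_n),(y_m)$ for which both iterated limits of $p$ exist. Assume $y_m\to y$ weakly and $\|x_n\|\le R$. By (4), (5) and compactness of $\{0,1\}^\Gamma$, we have $p(y,y_m)\to0$.

By (5), the supremum defining $p$ may be restricted to finite $B$. For such $B$ the seminorm $|\cdot|_B$ is weakly continuous, so $p(x,\cdot)$ is weakly lower semicontinuous. Moreover,

$$p(x_n,y_m)\le p(x_n,y)+p(y,y_m).$$

It follows that $\lim_n\lim_m p(x_n,y_m)=\ell:=\lim_n p(x_n,y)$, and that $\lim_m\lim_n p(x_n,y_m)\le\ell$.

For the reverse inequality, choose finite sets $B_n$ with $|x_n|_{B_n}-|y|_{B_n}\to\ell$. Choose $f_n\in F_{B_n}$ with $\|f_n\|\le1$ and $f_n(x_n)=|x_n|_{B_n}$. The sets $B_n$ lie in one countable set. Passing to a subsequence, we may therefore assume that $B_n\to B$ and that $f_n\to f\in F_B$ weakly. Then $|x_n|_{B_n}\to\ell+|y|_B$. There are also $g_n\in F_{B_n}$ with $g_n\to f$ in norm.

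Fix $\varepsilon>0$. Choose a finite $G\subseteq B$ and $f'\in F_G$ with $\|f-f'\|<\varepsilon$. Now fix $m$. By (5) there is a finite $H\subseteq\Gamma$ with

$$|y_m|_{G\cup(B\setminus H)}<|y_m|_G+\varepsilon.$$

Put $B_n'=G\cup(B_n\setminus H)$. The sequence $f_n-g_n\in F_{B_n}$ is weakly null, so deleting its coordinates in $H$ changes it by a norm null sequence. Adding $f'$ to the result gives $f_n'\in F_{B_n'}$ with $\|f_n'-f_n\|<\varepsilon$ for large $n$. For these $n$,

$$(1+\varepsilon)|x_n|_{B_n'}\ge f_n'(x_n)\ge|x_n|_{B_n}-\varepsilon R,$$

and hence $|x_n|_{B_n'}\ge|x_n|_{B_n}-2\varepsilon R$. Testing $p(x_n,y_m)$ on $B_n'$ and using (5), we get

$$\lim_n p(x_n,y_m)\ge\ell+|y|_B-|y_m|_G-(2R+1)\varepsilon.$$

The set $G$ is finite and independent of $m$, so $|y_m|_G\to|y|_G\le|y|_B$. Let $m\to\infty$ and then $\varepsilon\to0$. $\square$

**Lemma 5.** There are a Banach space $Z$, a linear isometric embedding $J:X\to Z$, and a set $\mathcal T$ of finite-rank operators $X\to Z$ of norm at most $2$, such that $\mathcal T$ satisfies (C1) and (C2) with $M=Y=X$, and $J$ lies in the pointwise closure of $\mathcal T$.

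*Proof.* Apply Lemma 2 to each $X_\alpha$ with $W=B_{X_\alpha}$, obtaining $\pi_\alpha$ and $r_{\alpha,k}$. Let

$$S=\{\sigma=(f,(s_\alpha))\in B_{X^*}\times\Delta^\Omega:\ \pi_\alpha s_\alpha=f|_{X_\alpha}\text{ for all }\alpha\}.$$

With the weak topology on $B_{X^*}$, this is a compact space projecting onto $B_{X^*}$. For $j\ge0$, let $S_j$ be the closed subset where $\|f\|\le4^{-j}$. Define

$$Z=\{z\in C(S):2^j\sup_{S_j}|z|\to0\},\qquad\|z\|=\max_{j\ge0}2^j\sup_{S_j}|z|.$$

This is a closed subspace of the $c_0$-sum of the spaces $C(S_j)$. In particular, bounded pointwise null sequences in $Z$ are weakly null.

Regard $Q_\alpha$ as a map into $X_\alpha$, and put

$$(Jx)(\sigma)=f(x),\qquad(R_{\alpha,k}x)(\sigma)=(\pi_\alpha r_{\alpha,k}s_\alpha)(Q_\alpha x).$$

The map $J$ is an isometry into $Z$. By Lemma 2(c), $|R_{\alpha,k}x|\le3\cdot4^{-j}\|Q_\alpha x\|$ on $S_j$. Thus $R_{\alpha,k}$ is a bounded finite-rank operator into $Z$. By Lemma 2(a), $R_{\alpha,k}x\to JQ_\alpha x$ uniformly on $S$. The bound on $S_j$ upgrades this to convergence in $Z$.

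Let $\mathcal C$ be the convex set of finite sums $\sum_{\alpha,k}c_{\alpha,k}R_{\alpha,k}$, where $c_{\alpha,k}\ge0$ and $\sum_kc_{\alpha,k}\le1$ for each $\alpha$. By Lemma 3, $J$ lies in the $\tau$-closure of $\mathcal C$. Set

$$\mathcal T=\{T\in\mathcal C:\|T\|\le2\}.$$

*Approximation of $J$.* We use the duality argument behind Grothendieck's theorem on the metric approximation property; compare [GS]. Suppose that, for some $x_1,\dots,x_q$ and $\varepsilon>0$, no $T\in\mathcal C$ satisfies both $\|T\|<2$ and $\max_i\|Tx_i-Jx_i\|<\varepsilon$. Hahn–Banach separation in $\mathcal K(X,Z)\times Z^q$ gives functionals $\phi,\nu_1,\dots,\nu_q$, not all zero, with

$$\phi(T)+\sum_i\nu_i(Tx_i-Jx_i)\ge2\|\phi\|+\varepsilon\sum_i\|\nu_i\|\qquad(T\in\mathcal C).$$

Extend $\phi$ using (F3), and let $T\to J$ in $\tau$. The left side tends to a number at most $\frac32\|\phi\|$, a contradiction.

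*Condition (C1).* For $x\in X_\alpha$, every $Tx$ lies in the closed convex hull of $0$ and the convergent sequence $(R_{\alpha,k}x)_k$. This hull is compact. The spaces $X_\alpha$ span a dense subspace and $\mathcal T$ is bounded, so (C1) holds for all $x$.

*Condition (C2).* Fix $\sigma=(f,(s_\alpha))\in S$, and let $\delta_\sigma\in Z^*$ be evaluation at $\sigma$. We show that $\{T^*\delta_\sigma:T\in\mathcal T\}$ is totally bounded. We have

$$T^*\delta_\sigma=\sum_\alpha Q_\alpha^*\Big(\sum_kc_{\alpha,k}\,\pi_\alpha r_{\alpha,k}s_\alpha\Big).$$

By Lemma 2(b), the $\alpha$th summand lies in a norm compact set $L_\alpha(s_\alpha)$ independent of $T$.

The ranges of the $Q_\alpha^*$ separate points of $X$, so by reflexivity they span a dense subspace of $X^*$. Given $j$, choose a finite $F\subseteq\Omega$ and $f_0\in\sum_{\alpha\in F}Q_\alpha^*X_\alpha^*$ with $\|f-f_0\|\le4^{-j}$. The functional $f_0$ vanishes on $X_\alpha$ for $\alpha\notin F$. So there is a point $\sigma'=(f-f_0,(s_\alpha'))\in S_j$ with $s_\alpha'=s_\alpha$ for $\alpha\notin F$. For all $T\in\mathcal T$,

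$$\|T^*\delta_{\sigma'}\|\le2^{1-j},\qquad T^*\delta_\sigma-T^*\delta_{\sigma'}\in\sum_{\alpha\in F}\big(L_\alpha(s_\alpha)-L_\alpha(s_\alpha')\big).$$

The last set is compact and $j$ is arbitrary, which proves total boundedness.

Consequently, if $(u_m)$ is weakly null and $T_m\in\mathcal T$, then $(T_mu_m)$ is bounded and pointwise null on $S$. It is therefore weakly null in $Z$. $\square$

**Proof of Theorem A(1).** For each $T\in\mathcal T$ and $0<\varepsilon\le1$, there is a finite set $A=A(T,\varepsilon)\subseteq\Gamma$ such that

$$\operatorname{dist}(x,E_A)\le2\operatorname{dist}(Jx,TX)+\varepsilon\|x\|\qquad(x\in X).\tag{6}$$

To see this, take a finite $\varepsilon/3$-net $(z_i)$ in the ball of radius $2$ of $TX$. Choose $x_i\in\operatorname{span}\{e_\gamma\}$ with $\|Jx_i-z_i\|\le\operatorname{dist}(z_i,JX)+\varepsilon/3$, and let $A$ contain their supports. If $\|x\|=1$, a point $z\in TX$ nearest to $Jx$ is within $\varepsilon/3$ of some $z_i$. Then

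$$\|x-x_i\|\le2\|Jx-z_i\|+\varepsilon/3\le2\|Jx-z\|+\varepsilon,$$

and (6) follows by homogeneity.

Consider all operators

$$X\oplus_\infty\mathbb R\to Z\oplus_\infty Z\oplus_\infty\mathbb R,\qquad(y,a)\mapsto(Ty,Uy,\varepsilon a),$$

where $T,U\in\mathcal T$, $0<\varepsilon\le1$, and $\|(U-J)|_{E_{A(T,\varepsilon)}}\|\le\varepsilon$. They have norm at most $2$, and this family inherits (C1) and (C2).

Let $D_2(x,y)$ be the distance that Lemma 1 assigns to $(x,\|x\|)$ and $(y,\|y\|)$. Then $D_2$ is a stable pseudometric, and $D_2(x,y)\le2\|x-y\|$. Since $J$ lies in the pointwise closure of $\mathcal T$ and each $E_{A(T,\varepsilon)}$ is finite-dimensional,

$$(Jx,Jx,0)\in K(x,\|x\|).$$

Suppose $D_1(x,y)<t$ and $D_2(x,y)<t$. By symmetry assume $\|x\|\le\|y\|$. There is a triple $(T,U,\varepsilon)$ as above with

$$\|Jx-Ty\|<t,\qquad\|Jx-Uy\|<t,\qquad\varepsilon\|y\|<t.$$

Let $A=A(T,\varepsilon)$. By (6), $\operatorname{dist}(x,E_A)<3t$. Since $D_1(x,y)<t$, we get $\operatorname{dist}(y,E_A)<4t$. A point $w\in E_A$ nearest to $y$ has $\|w\|\le2\|y\|$. Hence

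$$\|Uy-Jy\|\le3\|y-w\|+\varepsilon\|w\|<14t,$$

and so $\|x-y\|<15t$. The metric $d=\frac12\max\{D_1,D_2\}$ has the required properties. $\square$

## 5. Proof of Theorem B

Property $Q$ concerns tuples of a fixed length. We use tuples whose lengths are determined as they are built.

A *full tree* is a nonempty set of finite strictly increasing sequences in $\mathbb N$ that is closed under initial segments, has no infinite branch, and contains every increasing one-term extension $s^\frown n$ of each non-leaf $s$.

A *rule* designates, for each pair $(s,t)$ of nodes that are not both leaves, one of the two positions holding a non-leaf. A *run* of the rule starts at $(\emptyset,\emptyset)$. It repeatedly appends to the designated node an integer larger than all those used before. Every run ends at a pair of leaves.

For trees of fixed finite height, the next lemma goes back to [KM] and [R].

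**Lemma 6.** Let $L$ be the set of leaves of a full tree, and let $\rho:L\times L\to\mathbb R$ be bounded and stable. There is a number $c$ such that, for every rule and every $\eta>0$, some run ends at $(s,t)$ with $|\rho(s,t)-c|<\eta$. Each integer in the run may also be required to exceed any given bound depending on the earlier choices.

*Proof.* Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Define ultrafilters $p_s$ on the countable set $L$ by well-founded recursion. For a leaf $s$, let $p_s$ be principal at $s$. Otherwise, let $A\in p_s$ if and only if $\{n:A\in p_{s^\frown n}\}\in\mathcal U$.

By stability we may define

$$\hat\rho(s,t)=\lim_{u,p_s}\lim_{v,p_t}\rho(u,v)=\lim_{v,p_t}\lim_{u,p_s}\rho(u,v).$$

The first expression gives $\hat\rho(s,t)=\lim_{n,\mathcal U}\hat\rho(s^\frown n,t)$ when $s$ is not a leaf. The second gives the corresponding identity in $t$.

Put $c=\hat\rho(\emptyset,\emptyset)$. At step $i\ge1$, choose an integer as large as required that changes $\hat\rho$ by less than $2^{-i}\eta$. On pairs of leaves, $\hat\rho=\rho$. $\square$

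We also need a version of Pták's lemma on convex means [P] in which each weight is chosen before the object receiving it is known.

Let $\Lambda$ be a nonempty set, and consider the following game. At step $i$ we name a weight $a_i>0$, and then an opponent names $\lambda_i\in\Lambda$. The play stops after step $k$ if $a_1+\dots+a_k=1$.

**Lemma 7.** Let $\mathcal G$ be a nonempty family of finite sequences in $\Lambda$ that is closed under subsequences and has no infinite branch. For each $\delta>0$ we have a strategy under which every play stops, and

$$\sum_{i\in G}a_i\le\delta\quad\text{whenever }(\lambda_i)_{i\in G}\in\mathcal G.$$

*Proof.* Use induction on the ordinal rank of the tree $\mathcal G$. If $\mathcal G=\{\emptyset\}$, play $a_1=1$.

Otherwise put $\mathcal G_\lambda=\{\emptyset\}\cup\{g:\lambda^\frown g\in\mathcal G\}$. These families are closed under subsequences and have smaller rank than $\mathcal G$. The same holds for their finite unions, because the rank of a finite union of trees is the maximum of the ranks.

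Choose an integer $N\ge2/\delta$ and play $N$ rounds. In each round, take the union of $\{\emptyset\}$ and the families $\mathcal G_\lambda$ for all $\lambda$ named in earlier rounds. Use the strategy for this union and $\delta/2$, with all weights divided by $N$. Each round is finite and has total weight $1/N$.

Let $(\lambda_i)_{i\in G}\in\mathcal G$ with $G\neq\emptyset$. The round containing $\min G$ contributes at most $1/N$ to the sum. The part of the sequence in any later round belongs to $\mathcal G_{\lambda_{\min G}}$, so it contributes at most $\delta/(2N)$. The total is at most $\delta$. $\square$

**Proposition 8.** Suppose $X$ is not weakly sequentially complete. Then there is $\theta>0$ with the following property. For every bounded stable $\rho:B_X\times B_X\to\mathbb R$ and every $\varepsilon>0$, there are $u,v,u',v'\in B_X$ with

$$\|u-v\|\le6\varepsilon,\qquad\|u'-v'\|\ge\theta,\qquad|\rho(u,v)-\rho(u',v')|<\varepsilon.$$

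*Proof.* Choose a sequence $(x_n)$ in $B_X$ converging weak* to some $x^{**}\in X^{**}\setminus X$. Let $0<\theta<\operatorname{dist}(x^{**},X)$. For each $u\in X$ there is $f\in B_{X^*}$ with $\lim_nf(x_n-u)>\theta$. Hence there is $N(u)$ such that

$$\|u-v\|\ge\theta\quad\text{for all }v\in\operatorname{conv}\{x_n:n\ge N(u)\}.\tag{7}$$

Let $\Lambda$ be the set of integer intervals $[p,q]$ with $1\le p<q$. Put

$$\operatorname{osc}(f,I)=\max_{i,j\in I}|f(x_i-x_j)|.$$

Let $\mathcal G$ consist of the finite sequences $(I_1,\dots,I_r)$ in $\Lambda$ such that $\max I_i\le\min I_{i+1}$ for $i<r$, and some $f\in B_{X^*}$ satisfies $\operatorname{osc}(f,I_i)\ge\varepsilon$ for all $i$.

This family is closed under subsequences. An infinite branch would, by weak* compactness, give a single $f$ oscillating by at least $\varepsilon$ on all its intervals. That is impossible because $(f(x_n))$ converges. Fix a strategy from Lemma 7 with $\delta=\varepsilon$.

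Form a tree from $\emptyset$ and the increasing sequences $s=(n_1,\dots,n_k)$ for which the play against $[n_1,n_2],\dots,[n_{k-1},n_k]$ has not stopped during its first $k-1$ steps. Such a sequence determines the weights $a_1,\dots,a_k$. Put $\mu(s)=a_1+\dots+a_k$ and $\mu(\emptyset)=0$. This is a full tree, and its leaves are the nodes with $\mu(s)=1$.

For a leaf $s$, put $x_s=\sum_ia_ix_{n_i}\in B_X$. For every $n_{k+1}>n_k$ and every $f\in B_{X^*}$,

$$\sum_{i=1}^ka_i\operatorname{osc}(f,[n_i,n_{i+1}])\le3\varepsilon.\tag{8}$$

Indeed, all oscillations are at most $2$, and those of size at least $\varepsilon$ carry total weight at most $\varepsilon$.

Apply Lemma 6 to $(s,t)\mapsto\rho(x_s,x_t)$, with $\eta=\varepsilon/2$ and two different rules.

*First rule:* complete $s$, and then build $t$. Choose all entries of $t$ to be at least $N(x_s)$. By (7), the resulting points $u'=x_s$ and $v'=x_t$ satisfy $\|u'-v'\|\ge\theta$.

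*Second rule:* extend $s$ if $\mu(s)\le\mu(t)$, and otherwise extend $t$. Let the resulting leaves be $s=(n_1,\dots,n_k)$ and $t=(m_1,\dots,m_l)$. Write $A_i$ and $B_j$ for the partial sums of their weights, with $A_0=B_0=0$. The rule ensures that

$$n_i<m_j\iff A_{i-1}\le B_{j-1}.$$

Choose $n_{k+1}=m_{l+1}$ larger than all the entries. Each $r\in[0,1)$ lies in a unique intersection $[A_{i-1},A_i)\cap[B_{j-1},B_j)$. For these indices, $B_{j-1}<A_i$ and $A_{i-1}<B_j$, so $m_j<n_{i+1}$ and $n_i<m_{j+1}$. Thus either $m_j\in[n_i,n_{i+1}]$ or $n_i\in[m_j,m_{j+1}]$. In both cases, every $f\in B_{X^*}$ satisfies

$$|f(x_{n_i}-x_{m_j})|\le\operatorname{osc}(f,[n_i,n_{i+1}])+\operatorname{osc}(f,[m_j,m_{j+1}]).$$

Integrating over $r$ and using (8) gives $\|x_s-x_t\|\le6\varepsilon$. Take $u=x_s$ and $v=x_t$.

Both $\rho(u,v)$ and $\rho(u',v')$ differ by less than $\varepsilon/2$ from the constant of Lemma 6. $\square$

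**Proof of Theorem B.** By Theorem A, it suffices to consider an embedding $\varphi$ into a stable metric space $(M,d)$. Let $\kappa,\omega$ be its moduli. Suppose $X$ is not weakly sequentially complete, and take $\theta$ from Proposition 8.

If $\varphi$ is a uniform embedding of $B_X$, then it is bounded, because $B_X$ is bounded and convex. Apply the proposition to $\rho(u,v)=d(\varphi u,\varphi v)$. It gives $\kappa(\theta)\le\omega(6\varepsilon)+\varepsilon$ for all $\varepsilon>0$, contradicting $\kappa(\theta)>0$.

If $\varphi$ is a coarse embedding of $X$, apply the proposition to $\rho(u,v)=d(\varphi(Ru),\varphi(Rv))$, with $R\ge1$ and $\varepsilon=1/(6R)$. It gives $\kappa(R\theta)\le\omega(1)+1$ for all $R\geq1$, contradicting $\kappa(t)\to\infty$. $\square$

## 6. Proof of Theorem C

For $N\ge2$, put $k=2N(N+1)+1$, and let $V_N$ be the set of strictly increasing $k$-tuples of positive integers. For $c\in\{0,1\}$, call $(s,t)\in V_N^2$ a *$c$-edge of level $N$* if

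$$s_{i+cN}<t_i<s_{i+cN+1}\qquad(1\le i\le k-cN-1).$$

**Lemma 9.** Let $v^0,\dots,v^\ell=v^0$ be a closed walk in $V_N$ with $1\le\ell<N$. Suppose its $r$th step traverses a $c_r$-edge forwards ($\sigma_r=1$) or backwards ($\sigma_r=-1$). Then $\sum_r\sigma_rc_r=0$.

*Proof.* In either direction, the definition of an edge gives

$$v^{r-1}_j<v^r_{j-\sigma_rc_rN+1}\qquad(N+1\le j\le k-N-1).$$

Start at the middle index $j=N(N+1)+1$. Each step moves the index by at most $N+1$, so the inequality applies at all $\ell$ steps. With $b=\sum_r\sigma_rc_r$, we obtain $v^0_j<v^0_{j-bN+\ell}$. Hence $bN<\ell<N$, so $b\le0$. Reversing the walk gives $b\ge0$. $\square$

**The group.** Enumerate the disjoint union of the sets $V_N$ as $v_1,v_2,\dots$, and let $N_i$ be the level of $v_i$. Choose integers $z_{v_i}$ recursively so that

$$z_{v_i}>1+\sum_{j\le i}N_j+\sum_{j<i}N_jz_{v_j}.\tag{9}$$

To each $c$-edge $(s,t)$ of level $N$, attach the *generator* $z_t-z_s-c$, with *cost* $1/N$. For $n\in\mathbb Z$, take the infimum of the total costs of all expressions of $n$ as a finite signed sum of generators. Let $\|n\|$ be the minimum of this infimum and $1$. This is a group seminorm on $\mathbb Z$.

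We claim that $\|1\|=1$. Otherwise there is an expression

$$1=\sum_r\sigma_r(z_{t_r}-z_{s_r}-c_r),\qquad\sigma_r=\pm1,$$

of cost less than $1$. For each $N$, it has fewer than $N$ terms of level $N$. So the net coefficient $b_i$ of $z_{v_i}$ satisfies $|b_i|<N_i$.

Suppose all net coefficients at some level vanish. The edges of that level, oriented by their signs, then have equal indegree and outdegree at each vertex. They therefore decompose into closed walks. By Lemma 9, that level contributes zero to $\sum_r\sigma_rc_r$.

In particular, not all $b_i$ vanish, since that would give $1=0$. Let $i$ be the largest index with $b_i\ne0$. Only the levels $N_1,\dots,N_i$ can contribute to $\sum_r\sigma_rc_r$, so $|\sum_r\sigma_rc_r|\le\sum_{j\le i}N_j$. Consequently,

$$z_{v_i}\le|b_i|z_{v_i}\le1+\sum_{j\le i}N_j+\sum_{j<i}N_jz_{v_j},$$

contradicting (9). This proves the claim.

Let $G$ be the completion of $\mathbb Z/\{n:\|n\|=0\}$. It is a Polish group. The image $g$ of $1$ is nonzero and generates a dense subgroup.

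**WAP functions are constant.** Let $f$ be a continuous WAP function on $G$. We may assume that it is real-valued. By Grothendieck's double limit criterion (see [BBF, §1]), the function

$$\rho(s,t)=f\big((z_t-z_s)g\big)$$

is bounded and stable on $V_N\times V_N$.

The set $V_N$ is the set of leaves of the full tree of increasing sequences of length at most $k$. Write $|s|$ for the length of $s$. For $c\in\{0,1\}$, use the following rule: extend $s$ if it is not a leaf and $|s|\le|t|+cN$, and otherwise extend $t$. Every run of this rule ends at a $c$-edge.

By Lemma 6, there are a $0$-edge and a $1$-edge of level $N$ whose $\rho$-values differ by less than $1/N$. For a $c$-edge $(s,t)$, the point $(z_t-z_s)g$ is within $1/N$ of $cg$. Letting $N\to\infty$ gives $f(0)=f(g)$.

The same argument applies to every translate of $f$. So $f$ is constant on $\mathbb Zg$, and hence on $G$.

Finally, the matrix coefficients of a strongly continuous isometric representation on a reflexive space are continuous WAP functions. For $G$ they are all constant, so every such representation is trivial. $\square$
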